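\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_{\mathsf m}}
\newcommand{\s}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathsf E}
\newcommand{\Pf}{\mathfrak P}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\op}{\mathsf{op}}
\newcommand{\sw}{\mathsf{sw}}
\newcommand{\can}{\mathsf{can}}
\newcommand{\Nm}{\mathsf N}
\newcommand{\WR}{\mathsf R}
\DeclareMathOperator{\car}{\mathsf{char}}
\DeclareMathOperator{\Symm}{\mathsf{Sym}}
\DeclareMathOperator{\Symd}{\mathsf{Symd}}
\DeclareMathOperator{\Skew}{\mathsf{Skew}}
\DeclareMathOperator{\Nrd}{\mathsf{Nrd}}
\DeclareMathOperator{\Br}{\mathsf{Br}}
\DeclareMathOperator{\cores}{\mathsf{cor}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Int}{\mathsf{Int}}
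\DeclareMathOperator{\Lie}{\mathsf{Lie}}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\SU}{\mathsf{SU}}
\DeclareMathOperator{\Symp}{\mathsf{Sp}}
\DeclareMathOperator{\PGSp}{\mathsf{PGSp}}
\DeclareMathOperator{\SB}{\mathsf{SB}}
\DeclareMathOperator{\CH}{\mathsf{CH}}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mt}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Decomposability beyond capacity four]{Decomposability of algebras with involution beyond capacity four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
We show, in arbitrary characteristic, that a unitary involution in degree $8$ is totally decomposable exactly when two Brauer classes and one invariant of degree $3$ vanish. In particular, a central simple algebra of degree $8$ and exponent $2$ is a tensor product of quaternion algebras if and only if its Garibaldi--Parimala--Tignol invariant is zero. For orthogonal involutions in degree $16$, in characteristic different from $2$, we give a criterion in terms of groups of type $\E_8$.

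\smallskip\noindent
\emph{Classification (MSC 2020):} 11E72, 11E81, 16K20, 16W10, 20G41
\end{abstract}

\maketitle

\section{Introduction}

An algebra with involution is \emph{totally decomposable} if it is a tensor product, over its centre, of quaternion algebras with involution. These algebras are the counterparts of Pfister forms, and one would like to recognise them by their invariants. Becher--Grenier-Boley--Tignol \cite{BGT} achieve this in capacity four. They consider $F$-algebras with involution $(A,\s)$ of dimension $2^{n+3}$, which are orthogonal for $n=1$ (with $\car F\neq2$), unitary for $n=2$ and symplectic for $n=3$. To each of them they attach an $n$-fold Pfister form $\Pf_\s$ whose hyperbolicity is equivalent to total decomposability. The purpose of this article is to treat the next two terms of this sequence.

We write $H^3(F)$ for $H^3(F,\qq/\zz(2))$, and $e_3(\pi)\in H^3(F)$ for the Arason invariant of a quadratic $3$-fold Pfister form $\pi$.

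\begin{mt}
Let $F$ be a field, let $n\in\{4,5\}$, and let $(A,\s)$ be an $F$-algebra with involution with $\dim_FA=2^{n+3}$.
\begin{enumerate}
\item[$n=4:$] Suppose that $\s$ is unitary, so that $A$ has degree $8$ over its centre $Z$. If $(A,\s)$ is totally decomposable, then $A\otimes_ZA$ and the discriminant algebra $D(A,\s)$ are split. Whenever these two algebras are split, there is a class
\[
e_3(A,\s)\in H^3(F)\big/\cores_{Z/F}\bigl(Z^\times\cup[A]\bigr),
\]
compatible with field extensions, which is zero if and only if $(A,\s)$ is totally decomposable. If $(A,\s)\simeq(A',\s')\otimes_F(Z,\can)$ with $\s'$ symplectic, then this class is represented by $e_3(\Pf_{\s'})$.
\item[$n=5:$] Suppose that $\car F\neq2$ and that $\s$ is orthogonal, so that $A$ has degree $16$. Then $(A,\s)$ is totally decomposable if and only if $\Skew(\s)$ is isomorphic to the fixed Lie algebra of an automorphism of order $2$ of the split $F$-group of type $\E_8$.
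\end{enumerate}
\end{mt}

For $n=4$ there is no restriction on the characteristic or on the index, and $Z$ may be $F\times F$. Let $A$ be a central simple $F$-algebra of degree $8$ and exponent at most $2$. The invariant of $(A\times A^\op,\sw)$ is the class $\Delta(A)$ of $e_3(\Pf_\s)$ modulo $F^\times\cup[A]$, where $\s$ is any symplectic involution on $A$.

\begin{cor*}
The algebra $A$ is a tensor product of three quaternion algebras if and only if $\Delta(A)=0$. If $A$ is indecomposable, then it remains so over every extension of odd degree.
\end{cor*}

The invariant $\Delta(A)$ is due to Garibaldi--Parimala--Tignol \cite[\S11]{GPT} in characteristic different from $2$, and to Qu\'eguiner-Mathieu--Tignol \cite{QT26} in characteristic $2$. Its vanishing was known to be necessary for decomposability, and examples with $\Delta(A)\neq0$ are given in \cite{Ba} and \cite{QT26}. Whether it can vanish on an indecomposable algebra is left open in \cite{QT26}. The sufficient conditions in \cite{Ba} and \cite{QT26} concern decompositions adapted to a prescribed subfield. Karpenko \cite{Ka} showed that torsion in $\CH^2$ of the Severi--Brauer variety forces indecomposability. We obtain the converse in degree $8$ when $\car F\neq2$, see Corollary~\ref{C:deg8}. For unitary involutions, Barry--Masquelein--Qu\'eguiner-Mathieu \cite{BMQ} construct a relative invariant of degree $3$, and absolute ones under additional hypotheses on the algebra, such as even coindex.

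In the case $n=5$, Garibaldi \cite{Ga09} used the half-spin subgroup of $\E_8$ to define an invariant of degree $3$. His construction of groups of type $\E_8$ from four quaternion algebras underlies the necessity of our condition. Qu\'eguiner-Mathieu--Tignol \cite{QT18} showed, by examples of index $4$ and $8$, that the invariants of degree at most $3$ do not characterise total decomposability here. So the statement for $n=4$ does not carry over literally. We identify the missing obstruction: in characteristic $0$ and up to extensions of odd degree, it is given by Semenov's invariant of degree $5$ (Theorem~\ref{T:16}). We also show that it occurs for division algebras (Proposition~\ref{P:division}). We do not know whether the extensions of odd degree can be avoided in this cohomological reformulation, and we obtain no criterion for symplectic involutions in degree $16$.

The proofs rest on the fact that the cases $n=3,4,5$ correspond to symmetric subgroups of the groups of type $\E_{n+3}$. Such a subgroup has an open orbit on every flag variety, and rational points of this orbit produce decompositions. In Section~\ref{S:lattice} we apply this to $\E_6$ and $\E_8$, which settles the case $n=5$. The core of the argument for $n=4$ is in Section~\ref{S:descent}. There we show that a point of the open orbit in the $27$-dimensional flag variety of $\E_7$ gives a symplectic descent of the unitary involution, and that the discriminant Pfister form of this descent computes the Rost invariant. The class $e_3(A,\s)$ is constructed in Section~\ref{S:inv}. The last two sections contain the applications.

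Several ingredients are borrowed. The decisive one is the theorem of Garibaldi \cite{Ga01} (see also Chernousov \cite{Ch}) that the Rost invariant of split $\E_7$ has trivial kernel. We also use the case $n=3$ of \cite{BGT}. Reducing structure groups by means of open orbits is a well-known technique, used in \cite{Ga01} and, for the half-spin subgroup of $\E_8$, by Petrov--Rigby \cite{PR}. The description of a symmetric subalgebra by a twisted group algebra of the root lattice is found in work of Lurie \cite{Lu} and Thorne \cite{Th}.

\section{Cohomology in degree three}

This section collects what we need on invariants and on lifting to characteristic $0$. For algebras with involution we follow \cite{KMRT}. Torsors are taken in the flat topology, and $Y_\xi$ denotes the twist of an object $Y$ by a torsor $\xi$.

For the group $H^3(F)$ in arbitrary characteristic and the product $F^\times\times\Br(F)\to H^3(F)$ we refer to \cite[Part~II]{GMS}. The same source treats the Rost invariant $r\colon H^1(F,G)\to H^3(F)$ of an absolutely almost simple simply connected group $G$. If $\xi$ is a torsor under a subgroup of $G$, then $r(\xi)$ is the Rost invariant of the induced $G$-torsor. For a quadratic $3$-fold Pfister form $\pi$, the class $e_3(\pi)$ has order at most $2$, and it vanishes only when $\pi$ is hyperbolic \cite[\S16]{EKM}.

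\begin{thm}[\cite{Ga01}, \cite{Ch}]\label{T:kernel}
Let $\car F=0$ and let $G$ be split simply connected of type $\E_7$. Then every $\xi\in H^1(F,G)$ with $r(\xi)=0$ is trivial.
\end{thm}

An invariant is \emph{normalised} if it vanishes on the trivial torsor. The following lemma is standard.

\begin{lem}\label{L:inv}
Let $\car F=0$ and $d\geq1$.
\begin{enumerate}[$(1)$]
\item Every normalised invariant of $\mu_d$ with values in $H^3$ has the form $(y)\mapsto(y)\cup\beta$ for a unique $\beta\in\Br(F)$.
\item Let $Z/F$ be a quadratic field extension. A normalised invariant of $\WR_{Z/F}\mu_d$ with values in $H^3$ is zero if it vanishes over all fields containing $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
We use \cite[Part~I, \S\S9--12]{GMS}. Every torsor is a fibre of the $d$-th power map of the torus $\Gm\subset\mathbb A^1$, respectively $\WR_{Z/F}\Gm\subset\mathbb A^2$. The value of the invariant on the generic fibre is unramified on the torus, and it specialises to the values on the other fibres. A class unramified on affine space is constant.

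In $(1)$, subtracting a suitable $(t)\cup\beta$ removes the residue at $t=0$. The remaining constant is zero, as one sees at $t=1$. In $(2)$, the complement of the torus is an irreducible divisor whose function field contains $Z$. The residue along it can therefore be computed after extension to $Z$, so it is zero. Again the generic value is constant, hence zero.
\end{proof}

When $\car F=p>0$, we fix a complete discrete valuation ring $R$ with residue field $F$ and uniformiser $p$, and we denote its field of fractions by $\wt F$. Torsors over $F$ under smooth affine $R$-groups lift to $R$.

\begin{thm}[Kato \cite{Kato}, Gille {\cite[Th\'eor\`eme~2]{Gi}}]\label{T:lift}
There is an injective homomorphism $\iota\colon H^3(F)\to H^3(\wt F)$, compatible with corestriction along unramified extensions, such that $\iota((\bar x)\cup\beta_F)=(x)\cup\beta_{\wt F}$ for $x\in R^\times$ and $\beta\in\Br(R)$. If $\xi$ is a torsor over $R$ under a split almost simple simply connected group, then $\iota(r(\xi_F))$ and $r(\xi_{\wt F})$ agree up to a universal sign on the $p$-primary component.
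\end{thm}

The sign will play no role, since the classes that we compare have order at most $2$.

We recall the case $n=3$ of \cite{BGT}. Let $(A,\s)$ be symplectic of degree $8$. There is a biquadratic \'etale subalgebra $L\subseteq\Symd(\s)$. Choose a nontrivial element $\gamma$ of its Galois group and a linear form $s\colon L^\gamma\to F$ with kernel $F$. The space
\[
W=\{w\in\Symd(\s)\mid \ell w=w\gamma(\ell)\text{ for all }\ell\in L\}
\]
has dimension $8$, and $w^2\in L^\gamma$ for $w\in W$. The quadratic form $w\mapsto s(w^2)$ is similar to a $3$-fold Pfister form $\Pf_\s$ that is independent of all choices. It is hyperbolic if and only if $(A,\s)$ is totally decomposable \cite[\S7]{BGT}.

\begin{lem}\label{L:Pflift}
Let $F$ be infinite of positive characteristic. Let $(\mathcal A,\s)$ be an Azumaya $R$-algebra of degree $8$ with symplectic involution. Then $\iota(e_3(\Pf_{\s_F}))=e_3(\Pf_{\s_{\wt F}})$.
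\end{lem}

\begin{proof}
The module $\Symd(\s)$ is a direct summand of $\mathcal A$ of rank $28$ whose formation commutes with base change, as one checks in the split case. In particular it equals $\mathcal A\cap\Symm(\s_{\wt F})$.

Choose $L\subseteq\Symd(\s_F)$ as above, and lift a generator of the $F$-algebra $L$ to $x\in\Symd(\s)$. The element $x$ is a root of its Pfaffian characteristic polynomial, which is monic of degree $4$ over $R$. Hence $\mathcal L=R[x]$ is free of rank $4$ with reduction $L$. It is thus \'etale, and the Galois action on $L$ lifts to it. Choose a surjective linear form $s\colon\mathcal L^\gamma\to R$ with kernel $R$.

Let $\mathcal W$ be the intersection of $\mathcal A$ with the space $W$ defined by $\mathcal L_{\wt F}$ and $\gamma$. It is a direct summand of rank $8$. Its reduction is contained in the space $W$ defined by $L$, hence equal to it. So $w\mapsto s(w^2)$ is a quadratic form on $\mathcal W$ whose two fibres are similar to $\Pf_{\s_F}$ and $\Pf_{\s_{\wt F}}$.

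Write $\Pf_{\s_F}=\la1,-\bar a\ra\otimes\Nrd_{\mathcal Q_F}$ with $a\in R^\times$ and a quaternion $R$-algebra $\mathcal Q$. Nonsingular quadratic forms over $R$ are determined by their reductions. Hence $\Pf_{\s_{\wt F}}\simeq\la1,-a\ra\otimes\Nrd_{\mathcal Q_{\wt F}}$, and Theorem~\ref{T:lift} applies.
\end{proof}

\section{Root lattices and decomposability}\label{S:lattice}

In this section $\car F\neq2$ and $m\in\{6,8\}$. We relate groups of type $\E_m$ to algebras with involution of dimension $2^m$, which are symplectic for $m=6$ and orthogonal for $m=8$.

Let $\Lambda$ be the root lattice of type $\E_m$ and $\bar\Lambda=\Lambda/2\Lambda$. The map $\lambda\mapsto\frac12(\lambda,\lambda)$ induces a nonsingular quadratic form $q\colon\bar\Lambda\to\mathbb F_2$, with polar form $b$. The positive roots map bijectively onto $q^{-1}(1)$, which has $36$, respectively $120$, elements. Fix a bimultiplicative map $\kappa\colon\bar\Lambda\times\bar\Lambda\to\{\pm1\}$ with $\kappa(v,v)=(-1)^{q(v)}$. Let $A_0$ be the $F$-algebra with basis $(u_v)_{v\in\bar\Lambda}$, with multiplication and involution given by
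\[
u_vu_w=\kappa(v,w)u_{v+w},\qquad \s_0(u_v)=(-1)^{q(v)}u_v.
\]
A symplectic basis of $\bar\Lambda$ yields a total decomposition of $(A_0,\s_0)$. The dimension of $\Skew(\s_0)$ shows that $\s_0$ is symplectic for $m=6$ and orthogonal for $m=8$. The group $M=\Hom(\bar\Lambda,\mu_2)$ acts on $(A_0,\s_0)$ through the grading.

\begin{lem}\label{L:twists}
The twists of $(A_0,\s_0)$ by $M$-torsors are exactly the totally decomposable $F$-algebras with involution of the same degree and type as $(A_0,\s_0)$.
\end{lem}

\begin{proof}
Fix a symplectic basis $v_1,\dots,v_m$ of $\bar\Lambda$. The twists are the algebras with involution presented by generators $w_1,\dots,w_m$ with arbitrarily prescribed squares in $F^\times$ and with
\[
w_iw_j=(-1)^{b(v_i,v_j)}w_jw_i,\qquad \s(w_i)=(-1)^{q(v_i)}w_i.
\]
These are totally decomposable.

Conversely, let $(A,\s)$ be totally decomposable. Each quaternion factor has two anticommuting generators with squares in $F^\times$, each of them symmetric or skew-symmetric. The monomials in these generators form a basis of $A$ indexed by $\mathbb F_2^m$. On the monomial of index $v$ the involution acts by $(-1)^{q'(v)}$, where $q'$ is a nonsingular quadratic form whose polar form gives the commutation signs. As $\dim\Skew(\s)=\dim\Skew(\s_0)$, the forms $q'$ and $q$ take the value $1$ equally often, so they are isometric. The monomials corresponding to $v_1,\dots,v_m$ under an isometry give the required presentation.
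\end{proof}

Let $G$ be the split adjoint group of type $\E_m$ and $T$ a split maximal torus. By \cite[\S7.8]{Kac}, there are root vectors $X_\alpha$ such that $[X_\alpha,X_{-\alpha}]=-\alpha^\vee$, and $[X_\alpha,X_\beta]=\kappa(\alpha,\beta)X_{\alpha+\beta}$ whenever $\alpha+\beta$ is a root. Let $\theta$ be the automorphism of $G$ that inverts $T$ and sends $X_\alpha$ to $X_{-\alpha}$. Set $K=G^\theta$, so that $K\cap T=M$.

The elements $Z_\alpha=X_\alpha+X_{-\alpha}$, for $\alpha>0$, form a basis of $\Lie(K)$. We have $[Z_\alpha,Z_\beta]=\kappa(\alpha,\beta)Z_{\alpha+\beta}$ if $(\alpha,\beta)=-1$, and $[Z_\alpha,Z_\beta]=0$ if $(\alpha,\beta)=0$. Therefore
\[
\Lie(K)\to\Skew(\s_0),\qquad Z_\alpha\mapsto\tfrac12u_\alpha,
\]
is an $M$-equivariant isomorphism of Lie algebras. Over any extension of $F$, the automorphisms of the Lie algebra $\Skew(\s_0)$, which has type $\mathsf C_4$ or $\mathsf D_8$, extend uniquely to $(A_0,\s_0)$; see \cite{St}. Since $K$ is smooth, we obtain a homomorphism
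\[
\rho\colon K\to\Aut(A_0,\s_0)
\]
extending the action of $M$.

We use the following facts from the classification of involutions of simple groups. The group $K$ is connected. For $m=6$, the automorphism $\theta$ is outer and $\rho$ is an isomorphism. For $m=8$, the group $K$ is a half-spin group. In both cases, the automorphisms of order $2$ whose fixed group has dimension $\dim K$ form a single conjugacy class over a separable closure.

Let $(A,\s)$ have the same degree and type as $(A_0,\s_0)$. By an \emph{envelope} of $(A,\s)$ we mean an adjoint $F$-group of inner type $\E_m$ that has an automorphism of order $2$ with fixed Lie algebra isomorphic to $\Skew(\s)$.

\begin{thm}\label{T:envelope}
The algebra with involution $(A,\s)$ is totally decomposable if and only if it has a split envelope. For $m=6$ it has exactly one envelope up to isomorphism.
\end{thm}

\begin{proof}
The automorphism group of $(G,\theta)$ is $K\times\la\theta\ra$ for $m=6$ and $K$ for $m=8$. Moreover, the Lie algebra $\Skew(\s)$ determines $(A,\s)$. Hence the envelopes are the groups $G_\xi$, where $\xi\in H^1(F,K)$ and $\rho_*(\xi)$ is the class of $(A,\s)$. This proves the second statement.

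The group $G_\xi$ is split exactly when $\xi$ becomes trivial in $H^1(F,G)$. By Lemma~\ref{L:twists}, it remains to show that
\[
H^1(F,M)\to H^1(F,K)\to H^1(F,G)
\]
is exact. The composite is trivial, since it factors through $H^1(F,T)$. If $F$ is finite, then $H^1(F,K)$ is trivial by Lang's theorem, so assume that $F$ is infinite.

Let $P_0$ be a Borel subgroup containing $T$. As $P_0\cap\theta(P_0)=T$, we have $K\cap P_0=M$. Since $\dim K=\dim G/P_0$, it follows that $K/M$ is a dense open subvariety of $G/P_0$. If $\xi$ becomes trivial in $H^1(F,G)$, then $(G/P_0)_\xi\simeq G/P_0$ is a rational variety. Its open subvariety $(K/M)_\xi$ thus has an $F$-point, which means that $\xi$ comes from $H^1(F,M)$.
\end{proof}

For $m=8$ this is the case $n=5$ of the Main Theorem.

\section{Symplectic descents}\label{S:descent}

We now turn to type $\E_7$. In order to include characteristic $2$ we work with group schemes over $\zz$, and we use a maximal parabolic subgroup instead of a Borel subgroup.

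Let $G$ now be split simply connected of type $\E_7$ over $\zz$, with split maximal torus $T$. We identify the character group of $T$ with the subgroup of
\[
(\zz\ve_1\oplus\dots\oplus\zz\ve_8)/\zz(\ve_1+\dots+\ve_8)
\]
where the sum of the coordinates is even. The roots are the $\ve_i-\ve_j$ and the $\ve_i+\ve_j+\ve_k+\ve_l$, with distinct indices. The former define a subgroup $H=\SL_8/\mu_2$ with centre $C=\mu_4$. The centre of $G$ is $\mu_2\subset C$.

Let $\nu\in G(\zz)$ represent the element $-1$ of the Weyl group. It induces an outer automorphism of $H$, and $N=H\sqcup\nu H$ is a smooth subgroup of $G$. Conjugation gives an exact sequence
\[
1\to C\to N\to\Gamma\to1,\qquad \Gamma=\Aut(H)=\Aut(\mathbb M_8\times\mathbb M_8^\op,\sw).
\]
The set $H^1(F,\Gamma)$ classifies $F$-algebras with unitary involution $(B,\tau)$ of degree $8$ \cite[\S29.D]{KMRT}. A \emph{lift} of $(B,\tau)$ is a preimage of its class in $H^1(F,N)$.

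A unimodular alternating form on $\zz^8$, with adjoint involution $\s$, identifies $(\mathbb M_8\times\mathbb M_8^\op,\sw)$ with $(\mathbb M_8,\s)\otimes(\zz\times\zz,\can)$. It thereby defines a subgroup $\Gamma_0=\PGSp_8\times\zz/2\zz$ of $\Gamma$. The map $H^1(F,\Gamma_0)\to H^1(F,\Gamma)$ sends a pair $((A,\s),Z)$ to $(A,\s)\otimes(Z,\can)$.

The minuscule $G$-module of rank $56$ decomposes under $H$ as
\[
V=\textstyle\bigwedge^2\zz^8\oplus\bigwedge^2(\zz^8)^*,
\]
and $c\in C$ acts by $(x,y)\mapsto(cx,c^{-1}y)$. Let $Y\subset\mathbb P(V)$ be the $G$-orbit of the weight lines. It is a smooth projective scheme of relative dimension $27$. Its stabilisers are parabolic subgroups with Levi factor of type $\E_6$. In characteristic $0$, conjugation by either generator of $C$ defines one and the same automorphism $\theta$ of $G$. It has order $2$, it commutes with the action of $N$, and its fixed Lie algebra is $\Lie(H)$.

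\begin{lem}\label{L:orbit}
There is a point $o\in Y(\zz)$ whose stabiliser $S$ in $N$ has the following properties.
\begin{enumerate}[$(1)$]
\item $S$ is flat over $\zz$, and $U=N/S$ is an open subscheme of $Y$, dense in every fibre.
\item For a suitable alternating form, $N\to\Gamma$ maps $S$ into $\Gamma_0$. Over every field $F$, the sequence $1\to\mu_2\to S\to\Gamma_0\to1$ is exact and $H^1(F,S)\to H^1(F,\Gamma_0)$ is surjective.
\item In characteristic $0$, the stabiliser $P$ of $o$ in $G$ is opposite to $\theta(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda=\ve_1+\ve_2$, and consider the pairwise orthogonal roots $\beta_i=\lambda+\ve_{2i+1}+\ve_{2i+2}$ for $i=1,2,3$. For $I\subseteq\{1,2,3\}$, the weights $\lambda-\sum_{i\in I}\beta_i$ are the eight weights $\pm(\ve_{2j-1}+\ve_{2j})$ with $1\leq j\leq4$. Apply the three root elements $x_{-\beta_i}(1)$ to a basis vector of weight $\lambda$. The result is a sum, with signs, of basis vectors of these eight weights. It is thus a pair $(x_0,y_0)$ of unimodular alternating tensors. We let $o$ be the line that it spans.

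$(1)$ Over any algebraically closed field, the stabiliser of $o$ in $H$ preserves the line through $y_0$, so it has dimension at most $36$. Since $\dim H=63$ and $\dim Y=27$, equality holds and the orbit $Ho$ is open. The orbit map $N\to Y$ is therefore flat on every fibre, and hence flat. This gives $(1)$.

$(2)$ By the dimension count, the identity component of $S_\qq$ is $\Symp(y_0)/\mu_2$. We define $\Gamma_0$ by means of $y_0$. Over $\qq$ it is the normaliser of $\PGSp(y_0)$ in $\Gamma$, so it contains the image of $S_\qq$. By flatness, over $\zz$ the group $S$ contains $\Symp(y_0)/\mu_2$ and maps into $\Gamma_0$.

Over an algebraically closed field, the open orbits $H\nu o=\nu Ho$ and $Ho$ coincide, so $S$ meets $\nu H$. Hence $S_F\to(\Gamma_0)_F$ is surjective. Its kernel $S\cap C$ is defined by $c=c^{-1}$, so it is $\mu_2$.

The group $S$ acts on the line $o$ by a character whose restriction to $\mu_2$ is the inclusion $\mu_2\to\Gm$. The central extension in $(2)$ therefore splits after pushing out to $\Gm$. As $H^2(F,\mu_2)\to\Br(F)$ is injective, the connecting map $H^1(F,\Gamma_0)\to H^2(F,\mu_2)$ is trivial. This proves the surjectivity.

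$(3)$ The tensor $x_0$ is fixed by $\Symp(y_0)$, so it is a nonzero multiple of the inverse of $y_0$. In characteristic $0$ it follows that $\la x_0,y_0\ra\neq0$. The $G$-invariant alternating form on $V$ thus pairs $(x_0,y_0)$ and $(x_0,-y_0)$ nontrivially. The lines through these vectors have stabilisers $P$ and $\theta(P)$. With respect to a maximal torus of $P\cap\theta(P)$ they must have opposite weights. Hence $P$ and $\theta(P)$ are opposite.
\end{proof}

Let $\xi$ be a lift of $(B,\tau)$. An $F$-point of $U_\xi$ is the same as a reduction of $\xi$ to an $S$-torsor. It therefore provides an isomorphism $(B,\tau)\simeq(A,\s)\otimes(Z,\can)$ with $\s$ symplectic. The next theorem determines the discriminant Pfister form of this descent.

\begin{thm}\label{T:key}
Let $F$ be any field. If $\eta\in H^1(F,S)$ has image $((A,\s),Z)$ in $H^1(F,\Gamma_0)$, then $r(\eta)=e_3(\Pf_\s)$.
\end{thm}

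\begin{proof}
Assume first that $\car F=0$. By Lemma~\ref{L:orbit}, $L=P\cap\theta(P)$ is a $\theta$-stable Levi subgroup of $P$. Conjugation by $S$ preserves $P$ and commutes with $\theta$. Twisting by $\eta$ thus gives a parabolic subgroup $P_\eta$ of $G_\eta$ with a $\theta$-stable Levi subgroup $L_\eta$. We have
\[
\Lie(L)^\theta=\Lie(H)\cap\Lie(P)=\Lie(S),
\]
and the twist of this Lie algebra is $\Skew(\s)$. Being simple, it lies in the derived algebra of $\Lie(L_\eta)$. Furthermore $L_\eta$ is of inner type, because $G_\eta$ is. Hence the adjoint group of $L_\eta$ is the envelope of $(A,\s)$.

By Theorem~\ref{T:kernel}, $r(\eta)=0$ if and only if $\eta$ becomes trivial in $H^1(F,G)$. Since the centre of $G$ lies in a split torus, this holds if and only if $G_\eta$ is split, that is, if and only if the adjoint group of $L_\eta$ is split. By Theorem~\ref{T:envelope} and \cite{BGT}, this is equivalent to $\Pf_\s$ being hyperbolic. The same equivalence holds over every extension of $F$.

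If $\Pf_\s$ is hyperbolic, we are done. Otherwise $r(\eta)$ is a nonzero class that vanishes over the function field of the quadric of $\Pf_\s$. It has order $2$, since this quadric has a point of degree $2$. By the Merkurjev--Suslin theorem it lies in $H^3(F,\zz/2\zz)$. By \cite[Satz~5.6]{Ar}, the only such class is $e_3(\Pf_\s)$.

Assume now that $\car F>0$. We may suppose that $F$ is infinite, as otherwise $H^3(F)=0$. The $N$-torsor induced by $\eta$ lifts to a torsor $\xi$ over $R$. The scheme $U_\xi$ is smooth over $R$, so the $F$-point given by $\eta$ lifts to an $R$-point. Hence $\eta$ lifts to an $S$-torsor over $R$. Its image under $S\to\Gamma_0$ gives an Azumaya algebra with symplectic involution that lifts $(A,\s)$. The formula holds over $\wt F$, and it descends to $F$ by Theorem~\ref{T:lift} and Lemma~\ref{L:Pflift}.
\end{proof}

\section{Construction of the invariant in the unitary case}\label{S:inv}

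Let $F$ be any field and $(B,\tau)$ an $F$-algebra with unitary involution of degree $8$, with centre $Z$. We determine when $(B,\tau)$ has a lift and how the Rost invariant varies among the lifts.

The group $N$ acts on $C$ through $N/H$, by inversion. The twist of $C$ by any lift of $(B,\tau)$ is therefore
\[
C_Z=\{c\in\WR_{Z/F}\Gm\mid c^4=1,\ \Nm_{Z/F}(c)=1\}.
\]
Put $T_Z=\Gm\times\WR_{Z/F}\Gm$. There is an exact sequence
\begin{equation}\label{E:res}
1\to C_Z\xrightarrow{\ j\ }T_Z\xrightarrow{\ \psi\ }T_Z\to1,
\end{equation}
where $j(c)=(c^2,c)$ and $\psi(a,c)=(c\bar c,\,ac/\bar c)$. Indeed, $\psi(a,c)=1$ means that $\bar c=c^{-1}$ and $a=c^{-2}$, and then $a=\bar a$ means that $c^4=1$. Surjectivity follows by dimension. As $H^1(F,T_Z)=1$, we obtain a surjection and an injection
\[
\delta\colon F^\times\times Z^\times\to H^1(F,C_Z),\qquad j_*\colon H^2(F,C_Z)\to\Br(F)\times\Br(Z).
\]
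For a lift $\xi$ and $\zeta\in H^1(F,C_Z)$, let $\zeta\cdot\xi$ be the image of $\zeta$ in $H^1(F,N_\xi)\simeq H^1(F,N)$. The lifts of $(B,\tau)$ are then the classes $\delta(x,z)\cdot\xi$ with $x\in F^\times$ and $z\in Z^\times$.

\begin{prop}\label{P:exist}
$(B,\tau)$ has a lift if and only if $B\otimes_ZB$ and $D(B,\tau)$ are split.
\end{prop}

\begin{proof}
Let $(B_0,\tau_0)$ be the tensor product of $(Z,\can)$ with the split algebra with symplectic involution of degree $8$. By Lemma~\ref{L:orbit}$(2)$ it has a lift $\xi_0$. The group $H_0=H_{\xi_0}=\SU(B_0,\tau_0)/\mu_2$ is quasi-split.

After twisting by $\xi_0$, the classes in $H^1(F,N)$ and in $H^1(F,\Gamma)$ that lie over $[Z]\in H^1(F,\zz/2\zz)$ are those coming from $H_0$ and from $H_0/C_Z$, respectively. So $(B,\tau)$ has a lift if and only if it is represented by a class in $H^1(F,H_0/C_Z)$ with trivial image in $H^2(F,C_Z)$.

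The components of $j$ are the central characters of the fourth and the second exterior power. Hence $j_*$ maps this image, up to sign, to the classes of the corresponding Tits algebras of $\SU(B,\tau)$. These are $[D(B,\tau)]$ and $2[B]$; see \cite[\S27 and \S31]{KMRT}. The statement follows because $j_*$ is injective.
\end{proof}

\begin{prop}\label{P:vary}
For every lift $\xi$ of $(B,\tau)$ and all $x\in F^\times$ and $z\in Z^\times$,
\[
r(\delta(x,z)\cdot\xi)=r(\xi)+\cores_{Z/F}\bigl((z)\cup[B]\bigr).
\]
\end{prop}

\begin{proof}
If $\car F>0$, then $\xi$, the sequence \eqref{E:res} and the elements $x$ and $z$ lift to $R$. By Theorem~\ref{T:lift} we may therefore assume that $\car F=0$.

We first treat the case $z=1$. The class $\delta(x,1)$ is the image of $(x)\in H^1(F,\mu_2)$, where $\mu_2$ is the centre of $G$. By Lemma~\ref{L:inv}, there is $\beta\in\Br(F)$ such that $r(\delta(x,1)\cdot\xi)-r(\xi)=(x)\cup\beta$ over all extensions of $F$. Let $F'$ be the function field of the $G$-torsor induced by $\xi$. Over extensions of $F'$, both $\xi$ and $\delta(x,1)\cdot\xi$ induce the trivial $G$-torsor, because $\mu_2\subset T$. Hence $\beta_{F'}=0$. The variety of a semisimple simply connected group has only constant units and trivial Picard group, so $\Br(F)\to\Br(F')$ is injective. Thus $\beta=0$. As this applies to every lift, we may from now on take $x=1$.

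Suppose next that $Z=F\times F$, so that $B=A\times A^\op$ with $2[A]=0$. Then $C_Z=\mu_4$, and $\delta(1,(z_1,z_2))$ is the class of $z_1/z_2$ in $F^\times/F^{\times4}$. By Lemma~\ref{L:inv}, there is $\beta\in\Br(F)$ such that
\[
r((y)\cdot\xi)-r(\xi)=(y)\cup\beta
\]
over all extensions of $F$. We have to show that $\beta=[A]$. Over a splitting field of $A$, the group $H_\xi$ is split, its centre lies in a split torus, and so $(y)\cdot\xi=\xi$. By Amitsur's theorem, $\beta\in\{0,[A]\}$.

Assume that $\beta=0\neq[A]$. Then over any extension of $F$ all lifts of $(B,\tau)$ have the same Rost invariant. By Lemma~\ref{L:orbit}$(2)$ and Theorem~\ref{T:key}, over any extension of $F$ all symplectic involutions $\s$ on $A$ have the same $e_3(\Pf_\s)$. Let $F_1$ be the function field of the generalised Severi--Brauer variety $\SB_2(A)$. Over $F_1$, the algebra $A$ is Brauer equivalent to a quaternion division algebra $Q$. Over $F_1(t)$, consider the involutions adjoint to the hermitian forms $\la1,1,1,1\ra$ and $\la1,1,1,t\ra$ over $(Q,\can)$. By \cite[Proposition~8.6]{BGT} their invariants are $0$ and $(t)\cup[Q]\neq0$. This contradiction shows that $\beta=[A]$.

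Suppose finally that $Z$ is a field. The difference of the two sides of the formula depends only on $z$ modulo fourth powers, and it defines a normalised invariant of $\WR_{Z/F}\mu_4$. By the previous case it vanishes over all fields containing $Z$. By Lemma~\ref{L:inv} it is zero.
\end{proof}

Assume that $B\otimes_ZB$ and $D(B,\tau)$ are split. By Propositions~\ref{P:exist} and~\ref{P:vary}, the Rost invariants of the lifts of $(B,\tau)$ fill exactly one coset of $\cores_{Z/F}(Z^\times\cup[B])$ in $H^3(F)$. We define $e_3(B,\tau)$ to be this coset. It is compatible with field extensions, because the Rost invariant is.

\begin{thm}\label{T:unitary}
Let $(B,\tau)$ be an $F$-algebra with unitary involution of degree $8$, with centre $Z$.
\begin{enumerate}[$(1)$]
\item If $(B,\tau)\simeq(A,\s)\otimes(Z,\can)$ with $\s$ symplectic, then $e_3(B,\tau)$ is defined and is represented by $e_3(\Pf_\s)$.
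\item $(B,\tau)$ is totally decomposable if and only if $B\otimes_ZB$ and $D(B,\tau)$ are split and $e_3(B,\tau)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
$(1)$ By Lemma~\ref{L:orbit}$(2)$, the pair $((A,\s),Z)$ comes from an $S$-torsor. The induced $N$-torsor is a lift of $(B,\tau)$. By Theorem~\ref{T:key} its Rost invariant is $e_3(\Pf_\s)$.

$(2)$ Suppose that $(B,\tau)$ is totally decomposable. By \cite[(2.22)]{KMRT}, we have $(B,\tau)\simeq(A,\s)\otimes(Z,\can)$, where $(A,\s)$ is a tensor product of three quaternion $F$-algebras with their canonical involutions. Then $\s$ is symplectic and $\Pf_\s$ is hyperbolic, so the conditions hold by $(1)$.

Conversely, suppose that they hold. If $F$ is finite, then $(B,\tau)$ is determined by $Z$ and is totally decomposable. So let $F$ be infinite. Since $e_3(B,\tau)=0$, there is a lift $\xi$ with $r(\xi)=0$.

We claim that $Y_\xi(F)\neq\emptyset$. In characteristic $0$ this follows from Theorem~\ref{T:kernel}. In positive characteristic, lift $\xi$ to $R$. The generic fibre has trivial Rost invariant by Theorem~\ref{T:lift}. The twist of $Y$ over $R$ therefore has an $\wt F$-point, and being proper it has an $F$-point.

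It follows that $Y_\xi$ is the quotient of $G_\xi$ by a parabolic subgroup defined over $F$. It contains an affine space as a dense open subvariety, so $U_\xi(F)\neq\emptyset$. Hence $\xi$ is induced by some $\eta\in H^1(F,S)$. Let $((A,\s),Z)$ be the image of $\eta$ in $H^1(F,\Gamma_0)$. Then $(B,\tau)\simeq(A,\s)\otimes(Z,\can)$, and Theorem~\ref{T:key} gives $e_3(\Pf_\s)=r(\xi)=0$. Thus $\Pf_\s$ is hyperbolic. By \cite{BGT}, $(A,\s)$ is totally decomposable, and hence so is $(B,\tau)$.
\end{proof}

Both cases of the Main Theorem are now established.

\section{Consequences in degree eight}

We first show that total decomposability in the unitary case descends along extensions of odd degree. Then we turn to algebras without involution.

\begin{cor}\label{C:odd}
An $F$-algebra with unitary involution $(B,\tau)$ of degree $8$ that becomes totally decomposable over an extension $F'/F$ of odd degree is totally decomposable.
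\end{cor}

\begin{proof}
The Brauer classes of $B\otimes_ZB$ and $D(B,\tau)$ have $2$-power order and vanish over $F'$, so they are zero. Let $\xi$ be a lift of $(B,\tau)$. Some extension of $2$-power degree splits $Z$ and $B$, and $r(\xi)$ vanishes over it by Theorem~\ref{T:unitary}. So $r(\xi)$ has $2$-power order.

Set $Z'=Z\otimes F'$. By Theorem~\ref{T:unitary}, we have $r(\xi)_{F'}=\cores_{Z'/F'}((z)\cup[B_{F'}])$ for some $z\in Z'^\times$. The projection formula gives
\[
[F':F]\cdot r(\xi)=\cores_{Z/F}\bigl((\Nm_{Z'/Z}(z))\cup[B]\bigr).
\]
Hence $e_3(B,\tau)=0$.
\end{proof}

For $\car F\neq2$ and a central simple $F$-algebra $A$ of exponent $2$, Peyre \cite{Pe} identifies the torsion subgroup of $\CH^2(\SB(A))$ with
\[
\ker\bigl(H^3(F)\to H^3(F(\SB(A)))\bigr)\big/\bigl(F^\times\cup[A]\bigr).
\]
By Karpenko \cite[\S5]{Ka}, this group is zero if $A$ is a tensor product of quaternion algebras.

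\begin{cor}\label{C:deg8}
For a central simple $F$-algebra $A$ of degree $8$ and exponent $2$, the following are equivalent:
\begin{enumerate}[$(i)$]
\item $A$ is a tensor product of three quaternion algebras.
\item $A$ becomes such a tensor product over an extension of odd degree.
\item $\Delta(A)=0$.
\end{enumerate}
If $\car F\neq2$, they are further equivalent to:
\begin{enumerate}[$(i)$]
\setcounter{enumi}{3}
\item $\CH^2(\SB(A))$ is torsion-free.
\end{enumerate}
\end{cor}

\begin{proof}
Condition $(i)$ says that $(A\times A^\op,\sw)$ is totally decomposable. For every symplectic involution $\s$ on $A$, this algebra with involution is isomorphic to $(A,\s)\otimes(F\times F,\can)$. By Theorem~\ref{T:unitary}$(1)$ its invariant is $\Delta(A)$. The first three conditions are thus equivalent by Theorem~\ref{T:unitary}$(2)$ and Corollary~\ref{C:odd}. The implication $(i)\Rightarrow(iv)$ is Karpenko's. As $\Pf_\s$ is hyperbolic over $F(\SB(A))$, Peyre's theorem gives $(iv)\Rightarrow(iii)$.
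\end{proof}

\begin{rem}
Passing to a quotient of $H^3(F)$ cannot be avoided by using a Pfister form, as in capacity four. By \cite[Theorem~1.3]{Ba}, there is an indecomposable algebra $A$ of degree $8$ and exponent $2$ over a field $F$ of $2$-cohomological dimension $3$ with $\car F\neq2$. Suppose that some Pfister form $\pi$ over $F$ is hyperbolic over exactly those extensions that decompose $A$. It is anisotropic, so it is at most $3$-fold.

Let $\s$ be a symplectic involution on $A$, let $g$ be the generic element of $\Symm(\s)$, and put $\s'=\Int(g)\circ\s$. Over the rational function field of $\Symm(\s)$, the form $\pi$ is anisotropic. It becomes hyperbolic over the function fields of $\Pf_\s$ and of $\Pf_{\s'}$. The Subform Theorem \cite[(22.5)]{EKM} gives $\Pf_\s\simeq\pi\simeq\Pf_{\s'}$. By specialisation, over every extension of $F$ all symplectic involutions on $A$ have the same invariant. We saw in the proof of Proposition~\ref{P:vary} that this is false.
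\end{rem}

\section{Consequences in degree sixteen}

In this last section we express Theorem~\ref{T:envelope} for $m=8$ in cohomological terms. Let $\car F=0$, and let $(A,\s)$ be an $F$-algebra with orthogonal involution of degree $16$.

We recall from \cite[\S\S4--6]{Ga09} that $(A,\s)$ has an envelope if and only if its discriminant is trivial and a component of its Clifford algebra is split. In that case the envelopes are the groups $G_c$, for $c\in F^\times$, obtained from any one of them by twisting with the centre $\mu_2$ of its half-spin subgroup. Their Rost invariants have $2$-power order and satisfy
\[
r(G_c)=r(G_1)+(c)\cup[A].
\]
Their common class modulo $F^\times\cup[A]$ is Garibaldi's invariant, which we denote by $e_3(A,\s)$.

To a group $G'$ of type $\E_8$ with $r(G')=0$, Semenov \cite[Theorem~8.7]{Se} attaches a class $s(G')\in H^5(F,\zz/2\zz)$. It vanishes if and only if $G'$ splits over an extension of odd degree.

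\begin{thm}\label{T:16}
Assume that $(A,\s)$ has an envelope. The following are equivalent:
\begin{enumerate}[$(i)$]
\item $(A,\s)$ becomes totally decomposable over an extension of odd degree.
\item There are an extension $F'/F$ of odd degree and $c\in F'^\times$ such that $r(G_c)=0$ and $s(G_c)=0$ over $F'$.
\end{enumerate}
If $H^5(F,\zz/2\zz)=0$, they are further equivalent to $e_3(A,\s)=0$.
\end{thm}

\begin{proof}
The equivalence of $(i)$ and $(ii)$ follows from Theorem~\ref{T:envelope} and Semenov's theorem. If $(ii)$ holds, then $[F':F]\cdot r(G_1)=(\Nm_{F'/F}(c))\cup[A]$, so $e_3(A,\s)=0$. If $e_3(A,\s)=0$, then $r(G_c)=0$ for some $c\in F^\times$. When $H^5(F,\zz/2\zz)=0$, this gives $(ii)$ with $F'=F$.
\end{proof}

The examples of \cite{QT18} show that the condition in degree $5$ cannot be omitted in index $4$ or $8$. We close by deducing from them that it cannot be omitted in index $16$ either.

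\begin{prop}\label{P:division}
There is a division algebra with orthogonal involution $(A,\s)$ of degree $16$ that is not totally decomposable, although $e_3(A,\s)$ is defined and equal to zero.
\end{prop}

\begin{proof}
By \cite[Theorem~1.3]{QT18}, over some field $k$ of characteristic $0$ there is an algebra with orthogonal involution $(A_1,\s_1)$ of degree $16$ and index $4$ which is not totally decomposable, but becomes so over $k(\SB(A_1))$. Its discriminant and Clifford invariant are trivial, so it has an envelope. The invariant $e_3(A_1,\s_1)$ vanishes over $k(\SB(A_1))$. It thus vanishes over $k$, by the results of Peyre and Karpenko recalled above. Choose an envelope $G_1$ with $r(G_1)=0$, and let $K_1\subset G_1$ be the corresponding half-spin subgroup.

The $K_1$-torsor $G_1\to X=G_1/K_1$ defines an Azumaya algebra with involution on $X$, whose fibre at the origin is $(A_1,\s_1)$. Let $(A,\s)$ be its generic fibre. It has $(G_1)_{k(X)}$ as an envelope, so $e_3(A,\s)=0$.

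Over a field containing an algebraic closure of $k$, the group $G_1$ is split. By Theorem~\ref{T:envelope}, every totally decomposable orthogonal involution of degree $16$ over such a field occurs as the fibre at some point of $X$. Among these fibres is a generic tensor product of four quaternion algebras, which is a division algebra. On a smooth variety the index does not increase under specialisation. Hence $A$ is a division algebra.

Over the completed local ring of $X$ at the origin, the Azumaya algebra with involution is constant. If $(A,\s)$ were totally decomposable, then $(A_1,\s_1)$ would be so over an iterated Laurent series field over $k$. It therefore suffices to show that total decomposability descends from $k'((t))$ to $k'$, for any field $k'$ of characteristic $0$. Every $M$-torsor over $k'((t))$, with $M$ as in Section~\ref{S:lattice}, becomes isomorphic over $k'((\sqrt t))$ to one defined over $k'$. Moreover, for a linear algebraic group over $k'$, extension to a Laurent series field is injective on $H^1$ \cite{Fl}. The descent thus follows from Lemma~\ref{L:twists}.
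\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} J.~K. Arason, Cohomologische Invarianten quadratischer Formen, \emph{J. Algebra} 36 (1975).

\bibitem{Ba} D.~Barry, Decomposable and indecomposable algebras of degree $8$ and exponent $2$ (with an appendix by A.~S. Merkurjev), \emph{Math. Z.} 276 (2014); arXiv:1304.2620.

\bibitem{BMQ} D.~Barry, A.~Masquelein, A.~Qu\'eguiner-Mathieu, Degree $3$ relative invariant for unitary involutions, \emph{Ann. K-Theory} 7 (2022).

\bibitem{BGT} K.~J. Becher, N.~Grenier-Boley, J.-P. Tignol, The discriminant Pfister form of an algebra with involution of capacity four, arXiv preprint (2020), version of 7 September 2024.

\bibitem{Ch} V.~Chernousov, The kernel of the Rost invariant, Serre's conjecture II and the Hasse principle for quasi-split groups ${}^{3,6}D_4$, $E_6$, $E_7$, \emph{Math. Ann.} 326 (2003).

\bibitem{EKM} R.~Elman, N.~Karpenko, A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc., 2008.

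\bibitem{Fl} M.~Florence, Points rationnels sur les espaces homog\`enes et leurs compactifications, \emph{Transform. Groups} 11 (2006).

\bibitem{Ga01} S.~Garibaldi, The Rost invariant has trivial kernel for quasi-split groups of low rank, \emph{Comment. Math. Helv.} 76 (2001).

\bibitem{Ga09} S.~Garibaldi, Orthogonal involutions on algebras of degree $16$ and the Killing form of $E_8$ (with an appendix by K.~Zainoulline), \emph{Contemp. Math.} 493 (2009); arXiv:0712.4133.

\bibitem{GMS} S.~Garibaldi, A.~Merkurjev, J.-P. Serre, \emph{Cohomological invariants in Galois cohomology}, Amer. Math. Soc., 2003.

\bibitem{GPT} S.~Garibaldi, R.~Parimala, J.-P. Tignol, Discriminant of symplectic involutions, \emph{Pure Appl. Math. Q.} 5 (2009).

\bibitem{Gi} P.~Gille, Invariants cohomologiques de Rost en caract\'eristique positive, \emph{K-Theory} 21 (2000).

\bibitem{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge Univ. Press, 1990.

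\bibitem{Ka} N.~Karpenko, Codimension $2$ cycles on Severi--Brauer varieties, \emph{K-Theory} 13 (1998).

\bibitem{Kato} K.~Kato, Galois cohomology of complete discrete valuation fields, in \emph{Algebraic K-theory, Part II}, Lecture Notes in Math. 967, Springer, 1982.

\bibitem{KMRT} M.-A. Knus, A.~Merkurjev, M.~Rost, J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem{Lu} J.~Lurie, On simply laced Lie algebras and their minuscule representations, \emph{Comment. Math. Helv.} 76 (2001).

\bibitem{PR} V.~Petrov, S.~W. Rigby, The Allison--Faulkner construction of $E_8$, arXiv:2102.04261.

\bibitem{Pe} E.~Peyre, Products of Severi--Brauer varieties and Galois cohomology, \emph{Proc. Sympos. Pure Math.} 58.2 (1995).

\bibitem{QT18} A.~Qu\'eguiner-Mathieu, J.-P. Tignol, Orthogonal involutions on central simple algebras and function fields of Severi--Brauer varieties, \emph{Adv. Math.} 336 (2018); arXiv:1807.07045.

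\bibitem{QT26} A.~Qu\'eguiner-Mathieu, J.-P. Tignol, Descent and decomposability of algebras of exponent $2$ in characteristic $2$, arXiv:2610.40673.

\bibitem{Se} N.~Semenov, Motivic construction of cohomological invariants, \emph{Comment. Math. Helv.} 91 (2016); arXiv:0905.4384.

\bibitem{St} R.~Steinberg, Automorphisms of classical Lie algebras, \emph{Pacific J. Math.} 11 (1961).

\bibitem{Th} J.~Thorne, Arithmetic invariant theory and $2$-descent for plane quartic curves, \emph{Algebra Number Theory} 10 (2016).

\end{thebibliography}

\end{document}
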